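\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}

\title[Spectra of flows with non-degenerate saddles]{Simple spectrum and absolutely continuous spectrum for area-preserving flows with non-degenerate saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

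\begin{document}

\begin{abstract}
Fr\k{a}czek, Kanigowski and Ulcigrai proved that a typical minimal locally Hamiltonian flow with simple saddles has singular spectrum. We show that, in every genus, this spectrum is simple, that all symmetric tensor powers have simple spectrum, and that the convolution powers of the spectral type and their dilates and translates are pairwise singular. In particular, any two real rescalings of different absolute value are spectrally disjoint. We then show that singularity does not extend to flows with saddle loops. In finite-dimensional families parametrized by the periods and a time delay, almost every minimal component with asymmetric singularities has purely absolutely continuous spectrum. This holds in every genus and includes Arnold flows on the torus.
\end{abstract}

\maketitle

Smooth area-preserving flows with non-degenerate fixed points fall into two open classes. In the first, the typical flow is minimal and not mixing. In the second, there are saddle loops homologous to zero, and the minimal components are typically mixing. Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} showed that the spectrum is typically singular in the first class. Among the problems they left open are the spectral multiplicity in that class, the spectral disjointness of rescalings, and the nature of the spectrum in the second class.

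We solve the first two problems in Theorem~\ref{thm:min}. Theorem~\ref{thm:loop} answers the third for almost every member of natural finite-dimensional families, which is a weaker notion of typicality. The results are stated in Section~\ref{sec:main} and restated for special flows in Section~\ref{sec:sf}. Section~\ref{sec:outline} explains the proofs.

\section{Main results and background}\label{sec:main}

\subsection{Background material}
Let $M$ be a closed connected oriented surface with a smooth area form. A smooth closed one-form $\eta$ is dual, through the area form, to a vector field, whose flow $(\varphi_t)$ is called \emph{locally Hamiltonian}. We always take $\eta$ to be Morse. We write $\mathcal U_{\neg min}$ for the flows having a saddle loop homologous to zero and $\mathcal U_{min}$ for those having only saddles and no such loop. A property is \emph{typical} if it holds for all flows whose periods, relative to the set of fixed points, lie outside a Lebesgue null set. This is the notion used in \cite{FKU}.

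Put $U_tv=v\circ\varphi_t$. Let $U$ be this representation on the space $L^2_0$ of functions of mean zero, and $\sigma$ its maximal spectral type. The spectrum is \emph{simple} if $U$ has a cyclic vector. Two flows are \emph{spectrally disjoint} if their spectral types are mutually singular. A finite measure is \emph{Rajchman} if its Fourier transform vanishes at infinity. For $m\ge1$, $\kappa>0$ and $a\in\R$, let $\sigma_{m,\kappa,a}$ be the image of the convolution power $\sigma^{*m}$ under $s\mapsto\kappa s+a$.

\subsection{Multiplicity and disjointness for minimal flows}

\begin{theorem}[simple spectrum and spectral disjointness]\label{thm:min}
In every genus $g\ge2$, a typical flow in $\mathcal U_{min}$ has the following properties.
\begin{enumerate}
\item[(i)] The representation $U$ and each of its symmetric tensor powers have simple spectrum.
\item[(ii)] The measures $\sigma_{m,\kappa,a}$ corresponding to distinct triples $(m,\kappa,a)$ are mutually singular. Each of them is singular to every Rajchman measure.
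\end{enumerate}
\end{theorem}

The last assertion, for $\sigma$ itself, gives Theorems 1 and 2 of \cite{FKU}. By (ii), the flows $(\varphi_{\kappa t})$ and $(\varphi_{\kappa't})$ are spectrally disjoint for all nonzero real $\kappa,\kappa'$ with $|\kappa|\ne|\kappa'|$. This range is optimal, because the type $\sigma$ is symmetric. It also follows that every map $\varphi_t$, $t\neq0$, has simple spectrum, that the Gaussian flow built on $\sigma$ has simple spectrum, and that $(\varphi_t\times\varphi_t)$ has homogeneous spectrum of multiplicity two.

\subsection{Absolute continuity for flows with saddle loops}\label{sec:loops}
It is natural to ask whether singularity persists in $\mathcal U_{\neg min}$. It does not.

Suppose that all saddle connections of $\eta$ are loops homologous to zero, as is typically the case. Let $\Gamma$ be a closed transversal in a minimal component. If $\Gamma$ is cut at a separatrix and scaled to unit length, the return map is an interval exchange, and the return time has logarithmic singularities. These are \emph{asymmetric} (see \S\ref{sec:roofs}) for an open dense set of forms in $\mathcal U_{\neg min}$ \cite{Ra}.

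A \emph{period family} is a family $\eta_u=\eta+\sum u_i\eta_i$, with $u$ small, such that the $\eta_i$ are closed and vanish near the fixed points, and $u$ is a coordinate on the simplex of lengths of the exchanged intervals. Such families exist because these lengths are period coordinates for the component. For $c>0$, let $\varphi^{u,c}$ be the flow of $\eta_u$, smoothly slowed down in a collar of $\Gamma$ so that each crossing takes $c$ more units of time. This only changes the area form, so $\varphi^{u,c}$ is again locally Hamiltonian.

\begin{theorem}[absolutely continuous spectrum]\label{thm:loop}
In any genus, consider a period family whose return time has asymmetric singularities. For Lebesgue almost every $(u,c)$, the flow $\varphi^{u,c}$ has purely absolutely continuous spectrum on the minimal component containing $\Gamma$.
\end{theorem}

\subsection{Previous results}
Singular spectrum for symmetric singularities was proved over rotations by Fr\k{a}czek and Lema\'nczyk \cite{FL}, for two isomorphic saddles in genus two in \cite{CFKU}, and in general in \cite{FKU}. The last proof rests on the cancellations found by Ulcigrai \cite{U2}. The multiplicity is listed in \cite{FKU} as open even over rotations.

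Berk and Kanigowski \cite{BK} proved spectral disjointness of rational rescalings over rotations. In higher genus, the best result we know is that of Berk and Ulcigrai \cite{BU}: rational rescalings are disjoint in the weaker sense of Furstenberg. Ku{\l}aga-Przymus \cite{KP} gave examples of surface flows whose spectral type has a simple third symmetric power. The special case $\sigma\perp\sigma^{*m}$, $m\geq2$, of Theorem~\ref{thm:min} can already be deduced from the weak limits of \cite{FKU} and \cite[Proposition 10]{LPR}.

For asymmetric singularities, mixing is due to Sinai and Khanin \cite{SK}, Ulcigrai \cite{U1} and Ravotti \cite{Ra}. Logarithmic upper and lower bounds on its rate are in \cite{Ra,LL}. The spectral type is the subject of \cite[Question 35]{FK}, and is reported in \cite{FKU,BU} as unknown even on the torus. Lebesgue spectrum was proved in \cite{FFK} for toral flows with a strongly degenerate fixed point, where the shearing is polynomial.

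\subsection{Open questions}
In Theorem~\ref{thm:loop} the exceptional set may depend on the family, and a null set of delays is discarded. We do not prove absolute continuity for \emph{all} flows with typical periods. Nor do we decide whether the spectrum there is countable Lebesgue.

\section{Special flows results and reduction}\label{sec:sf}

\subsection{Interval exchanges and roofs}\label{sec:roofs}
Fix an irreducible permutation $\pi$ of $d\ge2$ symbols. For $\lambda$ in the open unit simplex $\Delta$, let $T=T_\lambda$ be the corresponding interval exchange (IET) of $I=[0,1)$, with endpoints $0=\beta_0<\dots<\beta_d=1$. Its translation vector is $\Omega_\pi\lambda$, where $\Omega_\pi$ is an antisymmetric matrix. Let $\rho(x)=\rho_\lambda(x)$ be the distance from $x$ to the endpoints, and let $S_kf$, $k\in\Z$, denote Birkhoff sums.

The special flow under a roof $f$ with $\inf f>0$ moves points of $I^f=\{(x,u):0\le u<f(x)\}$ upwards at unit speed, with $(x,f(x))$ identified with $(Tx,0)$. It preserves the normalized area $\mu$, and it is ergodic for almost every $\lambda$ \cite{Ve}. A roof has \emph{logarithmic singularities} if $f=f^{\rm p}+g$, where $g$ is absolutely continuous on each exchanged interval and
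\[
f^{\rm p}(x)=-\sum_{i:\,\beta_i<x}C_i^+\log(x-\beta_i)-\sum_{i:\,\beta_i>x}C_i^-\log(\beta_i-x),
\]
with $C_0^+,\dots,C_{d-1}^+,C_1^-,\dots,C_d^-\ge0$ not all zero. The singularities are \emph{symmetric} if $\sum C_i^+=\sum C_i^-$, and \emph{asymmetric} otherwise.

\begin{definition}\label{def:family}
Let $\cO$ be an open ball with closure in $\Delta$. Let $F_\lambda(x)$, $\lambda\in\cO$, be real functions which, where $\rho_\lambda(x)>0$, are $C^1$ in $(\lambda,x)$ and $C^2$ in $x$. They form an \emph{asymmetric family} if there are $C>1$ and numbers $b=b(\lambda)$ with $C^{-1}\le|b|\le C$ such that
\begin{gather}
|\partial_xF_\lambda|+|\partial_\lambda F_\lambda|\le C\rho_\lambda^{-1},\qquad|\partial_x^2F_\lambda|\le C\rho_\lambda^{-2},\label{A1}\\
\Big|\int_{\rho_\lambda\ge w}\partial_xF_\lambda\,dx-b\log\frac1w\Big|\le C\qquad(0<w<C^{-1}).\label{A2}
\end{gather}
\end{definition}

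For $f^{\rm p}+g$ with $g$ uniformly bounded, \eqref{A2} holds with $b=\sum C_i^--\sum C_i^+$.

\subsection{Results for special flows}

\begin{theorem}\label{thm:sym}
For almost every $\lambda\in\Delta$ and every roof $f$ with symmetric logarithmic singularities, the special flow over $T_\lambda$ under $f$ satisfies \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:min}.
\end{theorem}

\begin{theorem}\label{thm:asym}
Let $(f_\lambda)_{\lambda\in\cO}$ be an asymmetric family of non-negative functions. For almost every $(\lambda,c)\in\cO\times(0,\infty)$, the special flow over $T_\lambda$ under $f_\lambda+c$ has purely absolutely continuous spectrum on $L_0^2$.
\end{theorem}

For example, let $f$ be the roof of an Arnold flow, or $f(x)=-2\log x-\log(1-x)$. Then the flow under $f+c$ over the rotation by $\alpha$ has absolutely continuous spectrum for almost every $(\alpha,c)$.

\subsection{Reduction to special flows}
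\begin{proof}[Proof of Theorems~\ref{thm:min} and~\ref{thm:loop}]
A minimal flow in $\mathcal U_{min}$ is isomorphic to a special flow with symmetric logarithmic singularities, and a null set of lengths corresponds to a null set of periods \cite[\S2.3]{FKU}. So Theorem~\ref{thm:sym} implies Theorem~\ref{thm:min}.

In a period family the saddle loops persist \cite[\S2]{Ra}, and the flow near the saddles does not depend on $u$. The return time is a smooth function of $(u,x)$ plus the times spent near saddles. In Morse coordinates, the passage at transverse distance $h$ from a separatrix takes a time of the form $\int_h^1W(z,h/z)\,dz/z$ with $W$ smooth. This equals $W(0,0)\log(1/h)+O(1)$, and its first two derivatives are $O(h^{-1})$ and $O(h^{-2})$. Up to a smooth positive factor depending on $u$, $h$ is the distance to the corresponding endpoint. Hence \eqref{A1} and \eqref{A2} hold, and Theorem~\ref{thm:asym} implies Theorem~\ref{thm:loop}.
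\end{proof}

\section{Strategy and outline}\label{sec:outline}

\subsection{Symmetric singularities}
As in \cite{FKU}, we use rigid towers of almost full measure on which the Birkhoff sums of $f'$ cancel. Over such a tower the flow resembles a cylinder of closed orbits. We compute its limiting period function, which is strictly convex. Averaging a function along $K$ multiples of the shortest period concentrates it near the shortest orbit. There the shear is small and the flow is nearly cyclic. The multiplicity argument of Katok--Stepin and Chacon \cite{Ch} can therefore be applied to the \emph{averaged} functions.

Convolutions are separated by weak limits of Koopman operators, a method developed by Ageev, Ryzhikov, and Lema\'nczyk and Parreau (see \cite{KP,LPR}). Here the limits are quotients of Gamma functions. For rescalings we make an induced map close to the rotation by $1/K$. A degeneration to rotations of bounded type was used in \cite{BU}, and mixing at multiples of a rigid time appears in \cite{FKU}.

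\subsection{Asymmetric singularities}
We integrate by parts in the sheared direction, as in other proofs of absolute continuity \cite{ILR,FFK}. This bounds the part of the spectral density at time scale $N$ by the square of a twisted Birkhoff sum, with a gain of about $1/\log N$. A sieve inequality bounds that sum by the density at earlier scales. In $L^p$, for $p$ slightly above $1$, this yields a recursion which just fails to be summable. A small change of the lengths acts on the twisted sum like the Schr\"odinger evolution, and the Strichartz estimate then supplies the missing power of $\log N$.

\subsection{Organization}
Section~\ref{sec:base} states two facts about typical IETs. Theorems~\ref{thm:sym} and~\ref{thm:asym} are deduced from them in Sections~\ref{sec:sym} and~\ref{sec:asym}, which are independent of each other. The two facts are proved in Section~\ref{sec:RV}.

\section{Discrepancy and rigid towers}\label{sec:base}

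Given $\theta\in(0,1)$, let $\cD_N=\cD_N(T)$ be the least $D\ge1$ such that
\begin{equation}\label{disc}
\big|\#\{0\le j<r:T^jx\in E\}-r|E|\big|\le D\,(1+N|E|)^\theta
\end{equation}
for all $x\in I$, all $r\le N$ and all intervals $E\subset I$. For $N'\le N$ we have $\cD_{N'}\le(N/N')\cD_N$ and, by cutting orbits, $\cD_N\le\lceil N/N'\rceil\cD_{N'}$.

\begin{proposition}[discrepancy at every scale]\label{prop:disc}
There are $\theta,\epsilon_0\in(0,1)$ and $C>0$, depending only on $\pi$, such that $\Leb\{\lambda:\cD_N(T_\lambda)>t\}\le Ct^{-\epsilon_0}$ for all $N\ge2$ and $t>0$.
\end{proposition}

We use the exponent $\theta$ constructed in Section~\ref{sec:RV} throughout. A \emph{tower} $(J,h)$ is an open interval $J$ whose \emph{floors} $T^jJ$, $0\le j<h$, are disjoint intervals containing no endpoint. On $J$, the map $T^h$ is a translation by a number $\delta$, the \emph{drift}. A sequence of towers is \emph{regular} if
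\[
h_n\to\infty,\qquad h_n|J_n|\to1,\qquad\delta_n/|J_n|\to0,\qquad\sup_n\cD_{h_n}<\infty .
\]

\begin{proposition}[towers at two scales]\label{prop:towers}
For almost every $T$ there is $D$ with the following property. For each integer $K\ge2$ there are a regular sequence $(J'_m,h'_m)$ and towers $(J_m,h_m)$ with drifts $\delta_m$ such that
\[
h_m\to\infty,\quad\cD_{h_m}\le D,\quad h_m|J_m|\ge1-D/K,\quad h_m'\ge(K-1)h_m,\quad h'_m\delta_m\to1 .
\]
\end{proposition}

\section{Simple spectrum and spectral disjointness}\label{sec:sym}

In this section $T$ is ergodic and satisfies Proposition~\ref{prop:towers}, and $A=\sum C_i^+=\sum C_i^->0$. Let $(J_n,h_n)$ be any regular sequence. We often omit the index $n$. For $y\in(0,1)$, let $x_n(y)$ be the point of $J_n$ at relative position $y$.

\subsection{The period function}

\begin{lemma}\label{lem:period}
There is a function $\Phi(y)=-A\log\sin\pi y+b_0y+\mathrm{const}$, independent of the regular sequence, with the following property. For every compact interval $Y\subset(0,1)$ there is $M$ such that, uniformly in $y,y'\in Y$ and $0\le r\le h_n$,
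\begin{align}
|S_rf(x_n(y))-S_rf(x_n(y'))|&\le M|y-y'|+o(1),\label{shear}\\
S_{h_n}f(x_n(y))-S_{h_n}f(x_n(y'))&=\Phi(y)-\Phi(y')+o(1).\label{period}
\end{align}
\end{lemma}

\begin{proof}
The contribution of $g$ to the difference of the $r$-th sums is $(r/h)(y-y')\int g'+o(1)$. If $g'$ is a step function, this follows from \eqref{disc}. In general we approximate $g'$ in $L^1$; since the floors are disjoint, the resulting error is at most the $L^1$ distance.

For $f^{\rm p}$, fix $i<d$ and $x=x_n(y)$. Put $\mathcal N(u)=\#\{j<r:0<h(T^jx-\beta_i)\le u\}$ and $u_i=h(1-\beta_i)$. Integration by parts and \eqref{disc} give
\begin{equation}\label{parts}
\frac1h\sum_{j<r,\ T^jx>\beta_i}\frac1{T^jx-\beta_i}
=\frac rh(1+\log u_i)+\int_0^{u_i}\Big(\mathcal N(u)-\frac rhu\mathbf 1_{u>1}\Big)\frac{du}{u^2}+o(1).
\end{equation}
The integrand vanishes near $0$, uniformly for $y\in Y$, and is $O(u^{\theta-2})$. The same holds on the left of each endpoint. By symmetry the terms $(r/h)\log h$ cancel in $h^{-1}S_r(f^{\rm p})'(x)$, which is therefore bounded. This proves \eqref{shear}.

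Now let $r=h$. Fix $R$, and let $E$ be the part of $(\beta_i,\beta_i+R/h)$ outside the tower. Then $h|E|=\int S_h\mathbf 1_E$. The integrand is bounded, by \eqref{disc}, and vanishes off a set of measure at most $1-h|J|+h|\delta|\to0$. Hence $h|E|\to0$. After scaling by $h$, the successive floors to the right of $\beta_i$ thus converge to $(k,k+1)$, $k\ge0$. So $\mathcal N(u)\to\#\{k\ge0:k+y\le u\}$ for almost every $u$. By dominated convergence, \eqref{parts} minus $\log u_i$ tends to
\[
\lim_{R\to\infty}\Big(\sum_{0\le k\le R}\frac1{k+y}-\log R\Big).
\]
On the left of an endpoint, $y$ is replaced by $1-y$. The partial fraction expansion of the cotangent now shows that $h^{-1}S_h(f^{\rm p})'(x_n(y))$ tends to $-A\pi\cot\pi y$ plus a constant depending only on $f$. The convergence is bounded on $Y$, so \eqref{period} follows by integration.
\end{proof}

We have $\Phi''\ge A\pi^2$, and $\Phi$ has a unique minimum point $y_0$. Normalize $\Phi(y_0)=0$ and put $\tau_n=S_{h_n}f(x_n(y_0))$. For $q=(x,u)\in I^f$, let $y_n(q)$ be the relative position of $x$ in its floor, with $y_n=0$ outside the tower. For a finite union of intervals $B\subset(0,1)$, let $P_B$ be multiplication by $\mathbf 1_B\circ y_n$. This operator depends on $n$.

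\subsection{Weak limits}
Let $\mathcal C$ be the span of the functions $U_tv_0$, where $t\in\R$ and $v_0$ is smooth with compact support in the interior of $I^f$, away from the fibres over the endpoints. It is dense and invariant, so it is a core for the generator $v\mapsto\dot v$. For $v\in\mathcal C$, both $v$ and $\dot v$ are bounded, and for almost every $x$,
\begin{equation}\label{cont}
v(\varphi_t(x+z,0))\to v(\varphi_t(x,0))\quad\text{as }z\to0,\text{ locally uniformly in }t.
\end{equation}

\begin{lemma}\label{lem:limits}
We have $\tau_n/h_n\to\int f$. For $v,w\in L^2(\mu)$, $k\in\Z$, and any finite sum $\cA_n=\sum_jc_jU_{k_j\tau_n+t_j}$ with $k_j\in\Z$ and $t_j\in\R$,
\begin{align}
\langle P_BU_{k\tau_n}v,w\rangle&\to\int_B\langle U_{-k\Phi(y)}v,w\rangle\,dy,\label{weak}\\
\|\cA_nP_Bv\|^2&\to\int_B\Big\|\sum_jc_jU_{t_j-k_j\Phi(y)}v\Big\|^2dy.\label{norm}
\end{align}
\end{lemma}

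\begin{proof}
By \eqref{period}, the integral of $f$ over the part of the tower with $y\in Y$ is $|Y||J|\tau_n+o(1)$. Letting $Y$ exhaust $(0,1)$ and using $f\in L^1$, we get $|J|\tau_n\to\int f$ and $\mu(y_n\in B)\to|B|$.

Along an orbit, $y_n$ changes only on passing through the top or bottom of the tower. So $y_n\circ\varphi_t=y_n$ for all $t$ in a given bounded set, off a set of measure $o(1)$. Every weak limit point of $\mathbf 1_B\circ y_n$ is thus invariant, and equals $|B|$ by ergodicity. This is \eqref{weak} for $k=0$.

Let $x=T^jx_0$ with $x_0=x_n(y)$, $y\in Y$ and $j<h$. For large $n$ we have $T^hx=x+\delta$, and by Lemma~\ref{lem:period},
\[
S_hf(x)=S_hf(x_0)+S_jf(x_0+\delta)-S_jf(x_0)=\tau_n+\Phi(y)+o(1).
\]
Iterating forwards or backwards, we obtain for fixed $k$
\begin{equation}\label{return}
\varphi_{k\tau_n}(x,u)=\varphi_{u-k\Phi(y)+o(1)}(x+k\delta,0).
\end{equation}
For $v\in\mathcal C$, \eqref{cont} then shows that $v(\varphi_{k\tau_n}q)-v(\varphi_{-k\Phi(y_n(q))}q)\to0$ in $L^2$ on $\{y_n\in Y\}$. Cut $B\cap Y$ into intervals on which $\Phi$ is almost constant and apply the case $k=0$ to each. This gives \eqref{weak} for $v\in\mathcal C$, and then for all $v$ by density.

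Finally, \eqref{return} shows that $y_n\circ\varphi_{k\tau_n+t}-y_n\to0$ in measure. Hence
\[
\langle U_{k\tau_n+t}P_Bv,P_Bv\rangle=\langle P_BU_{k\tau_n}U_tv,v\rangle+o(1).
\]
Expanding the square and using \eqref{weak} proves \eqref{norm}.
\end{proof}

\subsection{Simplicity of the spectrum}
We first show that a thin part of the tower is almost contained in a cyclic subspace.

\begin{lemma}\label{lem:thin}
There is $C$ such that, for every small $\varepsilon>0$ and $B_0=(y_0-\varepsilon,y_0+\varepsilon)$, there are cyclic subspaces $Z_n\subset L^2(\mu)$ with
\[
\limsup_n\dist(P_{B_0}v,Z_n)\le C\varepsilon^{3/2}\|\dot v\|
\]
for every $v$ in the domain of the generator.
\end{lemma}

\begin{proof}
For $0\le l<(\tau_n-2)/\varepsilon$, let
\[
R_l=\{\varphi_t(x_n(y),0):y\in B_0,\ l\varepsilon\le t<(l+1)\varepsilon\}=\varphi_{l\varepsilon}R_0 .
\]
By \eqref{period}, these cells are disjoint and fill $\{y_n\in B_0\}$ up to measure $o(1)$. Their indicators lie in the cyclic subspace $Z_n$ generated by $\mathbf 1_{R_0}$.

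Let $M$ be the constant in \eqref{shear} for a fixed neighbourhood of $y_0$, and put $M'=2M+2$. If $q=(x,u)$ and $q'$ are in the same cell and $n$ is large, \eqref{shear} gives $q'=\varphi_{u+t}(x+z,0)$ with $|z|\le|J|$ and $|t|\le M'\varepsilon$. For $v\in\mathcal C$ it follows that
\[
|v(q')-v(q)|\le\int_{-M'\varepsilon}^{M'\varepsilon}|\dot v(\varphi_tq)|\,dt+r_n(q),
\]
where $r_n\to0$ boundedly almost everywhere, by \eqref{cont}. The same bound holds for the difference between $v(q)$ and the mean of $v$ on the cell. The integral is a function independent of $n$, of norm at most $2M'\varepsilon\|\dot v\|$. By \eqref{weak} with $k=0$, applying $P_{B_0}$ multiplies its norm by $\sqrt{2\varepsilon}$ in the limit. This proves the lemma on the core $\mathcal C$, and hence in general.
\end{proof}

\begin{proposition}\label{prop:simple}
The spectrum of $U$ is simple.
\end{proposition}

\begin{proof}
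Suppose not. Then there are unit vectors $v_1,v_2$ with orthogonal cyclic subspaces and the same spectral measure $\nu$. By ergodicity we may take $\nu$ with compact support in $\R\setminus\{0\}$. Constants below depend on this support but not on the large integer $K$. Put
\[
\cA_n=\frac1K\sum_{k<K}U_{k\tau_n},\qquad\varepsilon=K^{-1/4},\qquad B_1=(0,1)\setminus B_0 .
\]
By \eqref{norm},
\begin{equation}\label{fejer}
\|\cA_nP_Bv_i\|^2\to\iint_{B\times\R}\Big|\frac1K\sum_{k<K}e^{-iks\Phi(y)}\Big|^2dy\,d\nu(s).
\end{equation}
The integrand is at least $1/4$ for $|y-y_0|\le cK^{-1/2}$. Taking $B=(0,1)$ gives $\lim\|\cA_nv_1\|^2\ge cK^{-1/2}$, with a new $c>0$.

On $B_1$ the derivative $\Phi'$ is monotone and $|\Phi'|\ge A\pi^2\varepsilon$. Van der Corput's lemma gives $|\int_{B_1}e^{iks\Phi}dy|\le C/(|k|\varepsilon)$ for $k\ne0$ and $s\in\operatorname{supp}\nu$. Expanding the square, we see that the limit \eqref{fejer} for $B_1$ is at most $C\log K/(K\varepsilon)$. Since $\cA_n$ is a contraction preserving $Z_n$,
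\[
\limsup_n\dist(\cA_nv_i,Z_n)^2\le\limsup_n\big(\dist(P_{B_0}v_i,Z_n)+\|\cA_nP_{B_1}v_i\|\big)^2\le CK^{-3/4}\log K .
\]
In the direct integral decomposition of the Koopman representation, the fibres of $Z_n$ have dimension at most one. The vectors $\cA_nv_1$ and $\cA_nv_2$ are fibrewise orthogonal and of equal length. Therefore
\[
\dist(\cA_nv_1,Z_n)^2+\dist(\cA_nv_2,Z_n)^2\ge\|\cA_nv_1\|^2 .
\]
We obtain $cK^{-1/2}\le CK^{-3/4}\log K$, which is false for large $K$.
\end{proof}

\subsection{Convolution powers}
By \eqref{weak},
\begin{equation}\label{psi}
e^{ik\tau_ns}\to\psi(ks)\ \text{ weak-$*$ in }L^\infty(\sigma),\qquad\text{where }\psi(s)=\int_0^1e^{-is\Phi(y)}dy .
\end{equation}
As $|\psi(s)|<1$ for $s\ne0$, the measure $\sigma$ has no atoms. We use Cauchy's beta integral
\[
\int_0^1(2\sin\pi y)^{z+z'}e^{i\pi(z-z')(y-1/2)}dy=\frac{\Gamma(1+z+z')}{\Gamma(1+z)\Gamma(1+z')},\qquad\operatorname{Re}(z+z')>-1 .
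\]
It gives, for some real $t_0$,
\[
\psi(s)=e^{it_0s}\frac{\Gamma(1+z_1s+z_2s)}{\Gamma(1+z_1s)\Gamma(1+z_2s)},\qquad z_{1,2}=\frac{iA}2\pm\frac{b_0}{2\pi}.
\]
In particular $\psi$ has no real zeros.

\begin{lemma}\label{lem:gamma}
Let each of $(s_1,\dots,s_m)$ and $(s_1',\dots,s_l')$ consist of nonzero reals with distinct absolute values. Suppose that, for some $|\xi|=1$, we have $\prod_i\psi(ks_i)=\xi^k\prod_i\psi(ks_i')$ for all $k\ge1$. Then the two tuples agree up to a permutation.
\end{lemma}

\begin{proof}
Stirling's series gives $\psi(ks)=c(s)k^{-1/2}e^{k\ell(s)+R(k,s)}$ as $k\to\infty$, with $c(s)\ne0$ and
\[
R(k,s)\sim\sum_{j\text{ odd}}\frac{\alpha_j}{(ks)^j},\qquad\alpha_j=\frac{B_{j+1}}{j(j+1)}(w_0^j+w_1^j+w_2^j).
\]
Here $B_{j+1}\ne0$ are Bernoulli numbers, $w_0=1/(z_1+z_2)$, $w_1=-1/z_1$ and $w_2=-1/z_2$. The quotient of the two sides of the hypothesis has the form $ck^{(l-m)/2}e^{k\ell}(1+o(1))$ and equals $1$. Hence $e^\ell=1$, $l=m$ and $c=1$. Comparing the remaining terms gives
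\begin{equation}\label{powers}
\sum_is_i^{-j}=\sum_i(s_i')^{-j}\quad\text{for every odd $j$ with $\alpha_j\ne0$.}
\end{equation}
There are infinitely many such $j$. Otherwise, by linear independence of geometric progressions, the three nonzero numbers $w_i$ would split into pairs $\{w,-w\}$. Letting $j\to\infty$ in \eqref{powers} shows that the entries of smallest absolute value agree. Remove them and repeat.
\end{proof}

\subsection{Rescalings}

\begin{proposition}\label{prop:rescale}
There are $\tau'_n\to\infty$ such that $e^{i\tau_n's}\to\psi(s)$ and, for every $\kappa\in(0,1)$, $e^{i\kappa\tau_n's}\to0$, weak-$*$ in $L^\infty(\sigma)$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of towers.} Apply Proposition~\ref{prop:towers} with $K=n$, apply Lemma~\ref{lem:limits} to the regular sequence $(J'_m,h'_m)$, and choose $m=m(n)$ large. The function $\psi$ does not depend on $K$. So we obtain a regular sequence $(J_n,h_n)$, towers $(J_n',h_n')$ with drifts $\delta_n'$, and times $\tau_n'$ such that $e^{i\tau'_ns}\to\psi(s)$ and
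\[
\frac{\tau_n'}{h_n'}\to\int f,\quad\frac{h_n'}{h_n}\to\infty,\quad h_n'\delta_n\to1,\quad h_n'|J_n'|\to1,\quad h_n'\delta_n'\to0 .
\]
From now on $y_n$, $\tau_n$ and $P_B$ refer to $(J_n,h_n)$.

\emph{Step 2: time $t_n=\kappa\tau_n'$ rotates $y_n$ by $\kappa$.} All statements in this step hold in measure. By the ergodic theorem, $\varphi_{t_n}(x,u)$ lies over $T^rx$ with $r=(\kappa+o(1))h'$. Each passage through the tower adds $\delta/|J|=(1+o(1))h/h'$ to the relative position $y$, as long as it stays in $(0,1)$. If $y+\kappa<1$, the new position is therefore $y+\kappa+o(1)$. If $y+\kappa>1$, use that $T^{h'}x=x+\delta'$ with $\delta'=o(|J|)$, and go backwards $h'-r$ steps. The new position is $y+\kappa-1+o(1)$. Thus
\begin{equation}\label{rotate}
y_n\circ\varphi_{t_n}-\{y_n+\kappa\}\to0\quad\text{in measure.}
\end{equation}

\emph{Step 3: different positions are almost orthogonal.} Let $v,w\in L^2_0$. Partition $(0,1)$ into intervals $B$, choose $y_B\in B$, and let $B'=B+\kappa$ mod $1$. By \eqref{rotate},
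\[
\langle U_{t_n}v,w\rangle=\sum_B\langle U_{t_n}P_{B'}v,P_Bw\rangle+o(1).
\]
The operator $\cA_B=L^{-1}\sum_{l<L}U_{l\tau_n+l\Phi(y_B)}$ commutes with $U_{t_n}$, so each term is at most
\[
\|\cA_BP_{B'}v\|\,\|P_Bw\|+\|P_{B'}v\|\,\|(1-\cA_B^*)P_Bw\|
\]
in absolute value. Sum over $B$ using Cauchy--Schwarz, let $n\to\infty$ using \eqref{norm}, and then let the mesh tend to zero. The second sum disappears by dominated convergence, and we get
\[
\limsup_n|\langle U_{t_n}v,w\rangle|^2\le\|w\|^2\int_0^1\Big\|\frac1L\sum_{l<L}U_{l(\Phi(y)-\Phi(\{y+\kappa\}))}v\Big\|^2dy .
\]
By strict convexity, $\Phi(y)=\Phi(\{y+\kappa\})$ for at most two values of $y$. Since $\sigma$ has no atoms, the integrand tends to zero at all other $y$ as $L\to\infty$.
\end{proof}

\subsection{Final arguments}
\begin{proof}[Proof of Theorem~\ref{thm:sym}]
By \eqref{psi}, $e^{ik\tau_n(s_1+\dots+s_m)}\to\prod_i\psi(ks_i)$ weak-$*$ in $L^\infty(\sigma^{\otimes m})$. Functions of the sum form a weak-$*$ closed subspace. So there are functions $\Psi_{m,k}$ with
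\[
\prod_i\psi(ks_i)=\Psi_{m,k}(s_1+\dots+s_m)\quad\text{a.e.},
\]
and $e^{ik\tau_ns}\to\Psi_{m,k}(s)$ weak-$*$ in $L^\infty(\sigma^{*m})$. Almost every tuple has nonzero entries with distinct absolute values. By Lemma~\ref{lem:gamma}, the sum determines the tuple up to order on a set of full measure. By Proposition~\ref{prop:simple}, the $m$-th symmetric power of $U$ is multiplication by $e^{it(s_1+\dots+s_m)}$ on the symmetric functions in $L^2(\sigma^{\otimes m})$. This proves (i).

Suppose that $\sigma^{*m}$ and the translate of $\sigma^{*l}$ by $a$ have a nonzero common part. Pass to a subsequence with $e^{ia\tau_n}\to\xi$. On the common part, $\Psi_{m,k}(s)=\xi^k\Psi_{l,k}(s-a)$ for all $k$. So there are tuples as in Lemma~\ref{lem:gamma} with $\sum s_i=a+\sum s_i'$. The lemma forces $l=m$ and $a=0$. This treats triples with the same $\kappa$.

Next, Proposition~\ref{prop:rescale} shows that, along a subsequence, $e^{is\tau'_n/\kappa}$ has an almost nowhere vanishing weak-$*$ limit in $L^\infty(\sigma_{m,\kappa,a})$. The same functions tend to zero in $L^\infty(\sigma_{l,\kappa',a'})$ if $\kappa'<\kappa$, and in $L^\infty(\nu)$ if $\nu$ is Rajchman. This completes the proof of (ii).
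\end{proof}

\section{Absolute continuity for asymmetric singularities}\label{sec:asym}

\subsection{Reduction to twisted Birkhoff sums}

\begin{proposition}\label{prop:Lp}
There is $p>1$, depending only on $\pi$, such that for every asymmetric family $(F_\lambda)$ and almost every $\lambda\in\cO$, the numbers $c_k=\int_Ie^{iS_kF_\lambda}dx$, $k\in\Z$, are the Fourier coefficients of a function in $L^p(\T)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $G(x)=e^{2\pi imx}$, $m\in\Z$. For $s\ne0$, the functions $-sf_\lambda+2\pi m(T_\lambda-\mathrm{id})$ form an asymmetric family, with
\[
c_k(s)=\int_Ie^{-isS_kf}\,(G\circ T^k)\,\overline G\,dx .
\]
By Fubini's theorem, for almost every $\lambda$ the following holds for all $m$ and almost every $s$: the series $\sum_kc_k(s)e^{-ik\omega}$ is the Fourier series of a function $\varrho_s\in L^1(\T)$. This function is non-negative with mean one, because $(c_k(s))_k$ is positive definite. Fix such a $\lambda$, with $T_\lambda$ ergodic.

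For $\phi\in C_c^\infty(\R)$, define $v(x,u)=\sum_kG(T^kx)\phi(u-S_kf(x)-kc)$ on $I^{f+c}$. Let $\sigma_c$ be its spectral measure for the unnormalized area. Unfolding the inner product gives
\[
\langle U_tv,v\rangle=\frac1{2\pi}\sum_k\int|\hat\phi(s)|^2e^{ist}e^{-iksc}c_k(s)\,ds .
\]
The $k$-th term vanishes unless $|t|\ge|k|c-O(1)$. Hence, for $\alpha\in C_c^\infty(\R\setminus\{0\})$ and $\chi\in C_c^\infty(0,\infty)$,
\begin{align*}
\iint\alpha(s)\chi(c)\,d\sigma_c(s)\,dc&=\frac1{2\pi}\sum_k\int\alpha(s)|\hat\phi(s)|^2\hat\chi(ks)c_k(s)\,ds\\
&=\frac1{2\pi}\iint\alpha(s)\chi(c)|\hat\phi(s)|^2\varrho_s(sc)\,ds\,dc,
\end{align*}
where the series converges absolutely. Thus, for almost every $c$, the measure $\sigma_c$ is absolutely continuous away from $0$. A countable set of pairs $(m,\phi)$, independent of $c$, gives functions $v$ with dense span. By ergodicity, an atom at $0$ can only come from the constants.
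\end{proof}

The rest of this section proves Proposition~\ref{prop:Lp}.

\subsection{Tools from harmonic analysis}
Norms $\|\cdot\|_r$ are taken in $\omega\in\T=\R/2\pi\Z$. For a sequence $u$ on an interval of integers, put
\[
\|u\|_V=\sup_j|u_j|+\sup_{j_0<j_1<\cdots}\Big(\sum_i|u_{j_{i+1}}-u_{j_i}|^2\Big)^{1/2}.
\]
This norm is submultiplicative, and $\|e^{iu}\|_V\le1+\|u\|_V$ for real $u$. The square of its second term is at most $2\sup|u|$ times the total variation of $u$. We use three classical results.
\begin{enumerate}
\item[(H1)] For $1<r<\infty$, $\|\sum u_jy_je^{ij\omega}\|_r\le C_r\|u\|_V\|\sum y_je^{ij\omega}\|_r$, where $u$ is extended by zero. This is the multiplier theorem of Coifman, Rubio de Francia and Semmes \cite{CRS}, transferred to $\T$ by de Leeuw's theorem.
\item[(H2)] If $1<p\le2$ and $g_l$ has frequencies in $[2^l,2^{l+1})$, then $\|\sum g_l\|_p^p\le C_p\sum\|g_l\|_p^p$. This follows from the Littlewood--Paley inequality.
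\item[(H3)] The Strichartz estimate \cite{St}: $\|e^{it\partial_z^2}v\|_{L^6(\R^2)}\le C\|v\|_{L^2(\R)}$.
\end{enumerate}

For $X=\sum_{0\le j<N}y_je^{ij\omega}$, write $X^\zeta=\sum y_je^{i\zeta j^2+ij\omega}$. If $\cF_K$ is the Fej\'er kernel and $y_j=0$ outside $[0,N)$, then
\begin{equation}\label{blocks}
|X|^2*\cF_K=\frac1K\sum_{m\in\Z}\Big|\sum_{m\le j<m+K}y_je^{ij\omega}\Big|^2 .
\end{equation}

\begin{lemma}\label{lem:strich}
Fix $1<p\le2$ and $C>0$. For $1\le K\le N$ and $R=N/K$,
\begin{align}
\|X\|_{2p}^{2p}&\lesssim R^{p-1}\big\||X|^2*\cF_K\big\|_p^p,\label{bern}\\
NK\int_{|\zeta|\le C/(NK)}\|X^\zeta\|_{2p}^{2p}\,d\zeta&\lesssim R^{(p-1)/2}\big\||X|^2*\cF_K\big\|_p^p.\label{gain}
\end{align}
\end{lemma}

\begin{proof}
Let $v(z)=X(z/N)$ and $t=\zeta N^2$, so that $|t|\le CR$. Then $X^\zeta(z/N)=(k_t*v)(z)$, where $\hat k_t(\xi)=\chi(\xi)e^{it\xi^2}$ and $\chi\in C_c^\infty$ equals $1$ on $[0,1]$. Integration by parts gives $|k_t(z)|\lesssim z^{-2}$ for $|z|\ge C'R$. Put
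\[
m(z)^2=\int\frac{R\,|v(z')|^2}{(R+|z-z'|)^2}\,dz' .
\]
The function $m$ varies by a bounded factor on intervals of length $R$. Since $\cF_K\gtrsim K$ on $[-1/K,1/K]$, Minkowski's inequality bounds the mean of $m^{2p}$ over a period by a constant times $\||X|^2*\cF_K\|_p^p$.

Fix an interval $Q$ of length $R$, and let $m$ denote the value at its centre. Write $v=v_1+v_2$, where $v_1$ is the restriction of $v$ to the $C'R$-neighbourhood of $Q$. On $Q$ we have $|k_t*v_2|\lesssim m$. Also $\|v_1\|^2_{L^2}\lesssim Rm^2$, so the squares of the $L^2$ and $L^\infty$ norms of $k_t*v_1$ are $O(Rm^2)$. Thus $\int_Q|v|^{2p}\lesssim R^pm^{2p}$.

Over $|t|\le CR$ we have $\iint|k_t*v_1|^2\lesssim R^2m^2$ and, by (H3), $\iint|k_t*v_1|^6\lesssim R^3m^6$. H\"older's inequality gives $\iint|k_t*v_1|^{2p}\lesssim R^{2+(p-1)/2}m^{2p}$. Dividing these bounds by $R$ and $R^2$ respectively and averaging over $Q$ proves the lemma.
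\end{proof}

\subsection{Choice of parameters and notation}
From now on $N$ and $K$ are powers of two, and $n=\log N$. Put $\varkappa=1/(1-\theta)$ and $C_0=2/\epsilon_0$, and fix $p>1$ with
\begin{equation}\label{p}
(p-1)(1+\varkappa C_0)\le1/4 .
\end{equation}
By Proposition~\ref{prop:disc} and the Borel--Cantelli lemma, it suffices to fix $N_0$ and work on
\[
\cO_0=\{\lambda\in\cO:\cD_N\le n^{C_0}\text{ for all }N\ge N_0\}.
\]
Implied constants may depend on the family and on $N_0$, but not on $\lambda\in\cO_0$, and $N$ is large. Define
\[
a_j(x)=e^{iS_jF(x)},\qquad X_N(x)=\sum_{0\le j<N}a_j(x)e^{ij\omega},\qquad\cM(N)=\frac1N\sup_x\|X_N(x)\|_{2p}^2 .
\]
The supremum is over the points whose first $N$ iterates avoid the endpoints. We write $X_N[u]$ for the same sum with weights $u_j$. Finally, let
\[
d_N=\sum_{N\le k<2N}c_ke^{ik\omega},\qquad\Sigma_N=1+\sum_{K<N}\|d_K\|_p^p .
\]
By (H2), it suffices to show that $\Sigma_N$ is bounded for almost every $\lambda\in\cO_0$. We will use repeatedly that $\int_Ia_{j+k}\overline{a_j}\,dx=c_k$.

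\subsection{Shearing estimates}
Put $e_j(x)=S_jF'(x)-bnj$, so that
\begin{equation}\label{transport}
\partial_xX_N=bn\,\partial_\omega X_N+iX_N[e].
\end{equation}

\begin{lemma}\label{lem:e}
Let $R=n^{\varkappa(C_0+1)}$ and $r\le3N$. The sequence $(e_j(x))_{0\le j\le r}$ satisfies
\[
\|e(x)\|_V\lesssim N\log n+\sum_{j<r,\ \rho(T^jx)<R/N}\rho(T^jx)^{-1}.
\]
\end{lemma}

\begin{proof}
The last sum bounds the total variation contributed by the visits to $\{\rho<R/N\}$. Let $H=F'\mathbf 1_{\rho\ge R/N}$. By \eqref{A2}, $\int H=bn+O(\log n)$. It remains to show that $u_j=S_jH(x)-j\int H$ has $\|u\|_V\lesssim N$.

On each half of an exchanged interval, integrate by parts against the discrepancy of the intervals starting at the nearest endpoint. By \eqref{A1} and \eqref{disc},
\[
|u_j|\lesssim\cD_N\Big(\frac NRR^\theta+N^\theta+\int_{R/N}^1(Nt)^\theta\frac{dt}{t^2}\Big)\lesssim\cD_NNR^{\theta-1}\le\frac Nn .
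\]
The same argument applied to $\rho^{-1}\mathbf 1_{\rho\ge R/N}$ gives $S_r|H|\lesssim Nn$. So $u$ has total variation $O(Nn)$, and $\|u\|_V^2\lesssim(N/n)\cdot Nn$.
\end{proof}

Partition $I$ into the $O(N)$ intervals on which the itinerary of length $3N$ is constant. Let $\cG_N$ be what remains after removing a length $1/(Nn)$ from both ends of each. Then $|I\setminus\cG_N|\lesssim1/n$, and $\rho(T^jx)\ge1/(Nn)$ for $x\in\cG_N$ and $j<3N$. Lemma~\ref{lem:e} and the invariance of Lebesgue measure give
\begin{equation}\label{inte}
\int_{\cG_N}\|e(x)\|_V\,dx\lesssim N\log n .
\end{equation}

\begin{lemma}\label{lem:dN}
We have $\|d_N\|_p\lesssim\dfrac{\log n}n\,\cM(N)$.
\end{lemma}

\begin{proof}
Let $Z=X_{3N}\overline{X_N}$, and let $P$ be the projection onto the frequencies in $[N,2N)$. Then $Nd_N=P\int_IZ\,dx$ and $\|Z(x)\|_p\lesssim N\cM(N)$. The integral over $I\setminus\cG_N$ therefore has norm $O(N\cM(N)/n)$. As in \eqref{transport},
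\[
bn\,\partial_\omega Z=\partial_xZ-iX_{3N}[e]\,\overline{X_N}+iX_{3N}\,\overline{X_N[e]} .
\]
Integrate over $\cG_N$. The first term on the right gives $O(N)$ boundary values of $Z$. The other two are bounded by (H1) and \eqref{inte}. Hence
\[
\Big\|\partial_\omega\int_{\cG_N}Z\,dx\Big\|_p\lesssim\frac{\log n}nN^2\cM(N).
\]
Now apply (H1) to the sequence $1/k$ on $[N,2N)$, whose norm is $O(1/N)$.
\end{proof}

\subsection{Bounding twisted sums by earlier scales}
The next proof uses the device from Gallagher's proof of the large sieve \cite{Ga}.

\begin{lemma}\label{lem:sieve}
Let $\cD_N\le D\le n^{C_0}$, and let $K$ be the largest power of two not exceeding $N/(nD^\varkappa)$. Then, uniformly in $x$,
\begin{equation}\label{sieve}
\big\||X_N(x)|^2*\cF_K\big\|_p\lesssim N\Sigma_K^{1/p}.
\end{equation}
Moreover,
\begin{equation}\label{crude}
\cM(N)^p\lesssim(n\cD_N^\varkappa)^{p-1}\Sigma_N .
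\end{equation}
\end{lemma}

\begin{proof}
Note that $\log K\asymp n$. Cut $I$ into equal cells of length $\ell\in[\frac1{Kn},\frac2{Kn}]$. Since $N\ell\ge D^\varkappa$, \eqref{disc} shows that each cell contains at most $3N\ell$ of the points $T^mx$, $0\le m<N$.

In \eqref{blocks}, a block contained in $[0,N)$ has modulus $|X_K(T^mx)|$. There are $O(K)=O(N/n)$ truncated blocks. Only $O(K)$ cells are not contained in $\cG_K$, and they account for $O(N/n)$ further blocks. By (H1), all these blocks together contribute $O(N\cM(K)/n)$ to the $L^p$ norm.

On each remaining cell $Q$ we have $\ell\sup_Q|X_K|^2\le\int_Q|X_K|^2+2\ell\int_Q|X_K||\partial_xX_K|$. By \eqref{transport} at scale $K$, the remaining part of \eqref{blocks} is pointwise at most a constant times
\[
\frac NK\int_I\big(|X_K|^2+K^{-2}|\partial_\omega X_K|^2\big)dx+\frac{N\ell}K\int_{\cG_K}|X_K|\,|X_K[e]|\,dx .
\]
The first integral equals $\sum_{|k|<K}u_kc_ke^{ik\omega}$, where $u_k=\sum_{0\le j<K-|k|}(1+K^{-2}j(j+|k|))$. As $\|u\|_V\lesssim K$, its norm is $O(K\Sigma_K^{1/p})$ by (H1) and (H2). The second integral has norm $O(K^2\cM(K)\log n)$ by (H1) and \eqref{inte}. Thus
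\begin{equation}\label{presieve}
\frac1N\big\||X_N(x)|^2*\cF_K\big\|_p\lesssim\Sigma_K^{1/p}+\frac{\log n}n\cM(K).
\end{equation}
With \eqref{bern} and \eqref{p}, this gives
\[
\cM(N)\le Cn^{1/4}\Big(\Sigma_N^{1/p}+\frac{\log n}n\cM(K)\Big).
\]
Since $Cn^{-3/4}\log n<1/2$ for large $N$, and $\cM(N)\le N$ always, induction yields $\cM(N)\lesssim n^{1/4}\Sigma_N^{1/p}$. Using this bound for $\cM(K)$ in \eqref{presieve} gives \eqref{sieve}. Then \eqref{bern} with $D=\cD_N$ gives \eqref{crude}.
\end{proof}

\subsection{Varying the lengths}
Fix
\[
D=n^{(p-1)/(40\varkappa)},\qquad\cO_N=\{\lambda\in\cO_0:\cD_N\le D\},\qquad\mathbf v=(1,0,\dots,0,-1).
\]
Let $\lambda^0\in\cO_N$, and write $T_0$, $F_0$, $b$ for the corresponding objects. Put
\[
\gamma=\langle\lambda^0,\Omega_\pi\mathbf v\rangle=(\Omega_\pi\lambda^0)_d-(\Omega_\pi\lambda^0)_1 .
\]
By irreducibility, the first interval moves right and the last moves left, each by at least $\min_i\lambda_i^0$. So $|\gamma|\asymp1$. Fix a point $x_*$ whose $T_0$-orbit avoids the endpoints, and let $Y=X_{2N}(x_*)$, computed at $\lambda^0$.

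\begin{lemma}\label{lem:deform}
If $\lambda=\lambda^0+\epsilon\mathbf v\in\cO_N$ and $|\epsilon|\le N^{-2}$, then with $\zeta=\epsilon\gamma bn/2$,
\[
N\cM_\lambda(N)\lesssim D^{4\varkappa}(\log n)^2\|Y^\zeta\|_{2p}^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: cutting the orbit.} Let $w=C_1D^\varkappa/N$ with $C_1$ a large constant. By \eqref{disc}, for both $T_0$ and $T_\lambda$, any $N$ consecutive orbit points visit each interval of length $w$ at least once and at most $3Nw$ times. Take a $T_\lambda$-orbit segment of length $N$ and remove its visits to $\{\rho_\lambda<4w\}$. This removes $O(D^\varkappa)$ points and leaves $O(D^\varkappa)$ pieces. As $\|Y^\zeta\|_{2p}\ge1$, it suffices to bound the twisted sum along each piece by $CD^\varkappa\log n\,\|Y^\zeta\|_{2p}$.

\emph{Step 2: shadowing.} Let $x'_j=T_\lambda^jx'_0$, $j<r$, be a piece. Choose $j_0<N$ such that $x_0=T_0^{j_0}x_*$ satisfies $|x_0'-x_0|\le w$. Put $x_j=T_0^jx_0$ and $z_j=x_j'-x_j$. While the two itineraries agree, $z_{j+1}-z_j=\epsilon\,\Xi(x_j)$, where $\Xi$ equals $(\Omega_\pi\mathbf v)_i$ on the $i$-th interval. Hence $|z_j|\le2w$. The endpoints move by at most $|\epsilon|$, so by induction the itineraries agree for all $j<r$, and $\rho_j:=\rho_{\lambda^0}(x_j)\ge w$. Since $\int\Xi=\gamma$, \eqref{disc} gives
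\[
z_j=z_0+\epsilon\gamma j+O(|\epsilon|DN^\theta).
\]

\emph{Step 3: comparing phases.} On the segment from $(\lambda^0,x_j)$ to $(\lambda,x'_j)$, and on the rectangle it spans, the distance to the endpoints is comparable to $\rho_j$. By \eqref{A1},
\[
F_\lambda(x'_j)-F_0(x_j)=(z_0+\epsilon\gamma j)F_0'(x_j)+O\big(w^2\rho_j^{-2}+|\epsilon|DN^\theta\rho_j^{-1}\big).
\]
The counting bound of Step 1 gives $\sum\rho_j^{-2}\lesssim N/w$ and $\sum\rho_j^{-1}\lesssim Nn$. So the errors have absolute sum $O(Nw)$. The same bound and Lemma~\ref{lem:e} give $\|e\|_V\lesssim N\log n$ for $e_j=e_j(x_0)$, $j\le r$. Now $F_0'(x_m)=bn+e_{m+1}-e_m$, and summation by parts gives
\[
\sum_{m<j}(z_0+\epsilon\gamma m)F_0'(x_m)=\zeta j^2+\omega_0j+(z_0+\epsilon\gamma j)e_j-\epsilon\gamma\sum_{m=1}^je_m
\]
for a constant $\omega_0$. The last two terms have $V$-norm $O(wN\log n)$. Therefore
\[
a_j^\lambda(x_0')=a_j^{\lambda^0}(x_0)\,e^{i\zeta j^2+i\omega_0j}\,u_j,\qquad\|u\|_V\lesssim D^\varkappa\log n .
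\]
Up to a translation in $\omega$ and a unimodular factor, $\sum_{j<r}a_j^{\lambda^0}(x_0)e^{i\zeta j^2+ij(\omega+\omega_0)}$ is the part of $Y^\zeta$ with frequencies in $[j_0,j_0+r)$. An application of (H1) finishes the proof.
\end{proof}

\subsection{Final arguments}
\begin{proof}[Proof of Proposition~\ref{prop:Lp}]
Put $\mathcal E_N(\lambda)=\cM(N)^p/(n^{p-1}\Sigma_N)$. We claim that, for some $\epsilon_1>0$,
\begin{equation}\label{claim}
\int_{\cO_0}\mathcal E_N\,d\lambda\lesssim n^{-\epsilon_1}.
\end{equation}
By \eqref{crude} and \eqref{p}, $\mathcal E_N\lesssim\cD_N^{\epsilon_0/2}$. So Proposition~\ref{prop:disc} bounds the integral over $\cO_0\setminus\cO_N$ by $CD^{-\epsilon_0/2}$, which is a negative power of $n$.

Cut the lines parallel to $\mathbf v$ into segments of parameter length $N^{-2}$. On a segment $S$ meeting $\cO_N$, choose $\lambda^0\in S\cap\cO_N$ where $\Sigma_N$ is at most twice its infimum over $S\cap\cO_N$. Apply \eqref{sieve} to $Y$, with $2N$ and $2D$ in place of $N$ and $D$, so that $K\asymp N/(nD^\varkappa)$. As $\epsilon$ ranges over $[-N^{-2},N^{-2}]$, $\zeta$ ranges over a centred interval of length comparable to $D^{-\varkappa}/(NK)$. By \eqref{gain},
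\[
N^2\int_{|\epsilon|\le N^{-2}}\|Y^\zeta\|_{2p}^{2p}\,d\epsilon\lesssim D^\varkappa(nD^\varkappa)^{(p-1)/2}N^p\,\Sigma_N(\lambda^0).
\]
Lemma~\ref{lem:deform} and the choice of $\lambda^0$ now give
\[
N^2\int_{S\cap\cO_N}\mathcal E_N\,d\epsilon\lesssim D^{10\varkappa}(\log n)^4n^{-(p-1)/2}=(\log n)^4n^{-(p-1)/4}.
\]
Fubini's theorem proves \eqref{claim}.

By Lemma~\ref{lem:dN},
\[
\Sigma_{2N}=\Sigma_N+\|d_N\|_p^p\le\Big(1+C\frac{(\log n)^p}n\mathcal E_N\Big)\Sigma_N .
\]
Here $n$ runs over the multiples of $\log2$. By \eqref{claim}, $\sum_N(\log n)^pn^{-1}\mathcal E_N$ is finite for almost every $\lambda\in\cO_0$. For such $\lambda$ the sequence $\Sigma_N$ is bounded.
\end{proof}

\section{Discrepancy and towers via Rauzy--Veech induction}\label{sec:RV}

It remains to prove Propositions~\ref{prop:disc} and~\ref{prop:towers}. The bound \eqref{disc} is a scale-invariant form of Zorich's deviation estimate \cite{Zo}, close to the estimates of \cite{U2}. The idea of combining a good past of the induction with a prescribed future is taken from \cite{FKU}.

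\subsection{Properties of the induction}
Let $\mathbb P$ be normalized Lebesgue measure on $\Delta$. At step $n$, the induction gives an interval $I^{(n)}$ and $d$ towers partitioning $I$, with base lengths $\lambda^{(n)}$ and heights $h^{(n)}$. For $m\le n$ we have $\lambda^{(m)}=Q\lambda^{(n)}$ and $h^{(n)}=Q^{\mathsf T}h^{(m)}$. Here $Q_{ij}$ is the number of visits of one passage through tower $j$ of step $n$ to any given floor of tower $i$ of step $m$. Let $\cB_n$ be the $\sigma$-algebra generated by the first $n$ arrows of the path in the Rauzy diagram. We use the following facts; see \cite{Ve,AGY}.
\begin{enumerate}
\item[(R1)] The diagram is finite and strongly connected, and contains a path $\gamma_0$ with positive matrix. One step at most doubles the largest height, which tends to infinity almost surely. The $\cB_n$ generate the Borel sets modulo null sets.
\item[(R2)] Given $\cB_n$, the vector $\lambda^{(n)}/|I^{(n)}|$ has density proportional to $\langle h^{(n)},\cdot\rangle^{-d}$ on $\Delta$.
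\item[(R3)] (Kerckhoff's lemma, \cite[Corollary 1.7]{Ke}, \cite[Theorem A.2]{AGY}.) There is $C$ such that, given $\cB_n$, with probability at least $1/C$ some $n'\ge n$ satisfies both $\max h^{(n')}\le C\min h^{(n')}$ and $\max h^{(n')}\le C\max h^{(n)}$.
\end{enumerate}

\subsection{Balanced times}
Let $n_0=0$, and let $n_{l+1}$ be the first time at which a copy of $\gamma_0$ begun at or after $n_l$ is completed. We call step $n_l$ \emph{level $l$}, and put $H_l=\max h^{(n_l)}$. By positivity, there is a constant $\nu$ such that
\begin{equation}\label{balance}
\min h^{(n_l)}\ge H_l/\nu,\qquad|I^{(n_l)}|\le\nu/H_l,\qquad H_{l+1}\ge(1+1/\nu)H_l .
\end{equation}
By (R1)--(R3), there are $c,C_1>0$ such that, after any finite path, with conditional probability at least $c$ a new copy of $\gamma_0$ is completed before the largest height grows by a factor $C_1$. Repeating this trial gives $\mathbb P(H_{l+1}>(2C_1)^jH_l\mid\cB_{n_l})\le(1-c)^j$. Hence there are $\epsilon\in(0,1)$ and $C_2>1$ with
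\begin{equation}\label{moment}
\mathbb E\big[(H_{l+k}/H_l)^\epsilon\mid\cB_{n_l}\big]\le C_2^k .
\end{equation}
Define $\Lambda$ by $C_2e^{-\epsilon\Lambda/2}=1/2$, and put
\[
W_L=\max_{0\le k\le L}e^{-\Lambda k}H_L/H_{L-k}\ge1 .
\]

\begin{lemma}\label{lem:W}
There are $\theta\in(0,1)$ and $C$ such that $\cD_{H_L}\le CW_L$ for all $L$.
\end{lemma}

\begin{proof}
The matrix $Q$ from level $l$ to level $l+k$, $k\geq1$, contains $k$ copies of the positive matrix of $\gamma_0$. By Birkhoff's contraction theorem, its columns and $\lambda^{(n_l)}$ are within distance $O(\vartheta^k)$ of each other in the Hilbert metric, for a constant $\vartheta<1$. Since $\langle\lambda^{(n_l)},h^{(n_l)}\rangle=1$, this means that
\begin{equation}\label{Q}
Q_{ij}=\lambda_i^{(n_l)}h_j^{(n_{l+k})}e^{O(\vartheta^k)} .
\end{equation}
We may assume that $\vartheta\ge(1+1/\nu)^{-1}$.

Let $r\le H_L$, let $E$ be an interval, and put $R=1+H_L|E|$ and $k=\lfloor\log R/(4\Lambda)\rfloor+1$. If $2k>L$, the left side of \eqref{disc} is at most $H_L\le W_Le^{2\Lambda k}\le CW_L\sqrt R$.

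Otherwise, approximate $E$ from inside and outside by unions of floors of level $L-2k$. This changes its length by at most $2\nu/H_{L-2k}$. Approximate the orbit segment from inside and outside by complete passages through towers of level $L-k$. This changes its length by at most $2H_{L-k}\le2\vartheta^kH_L$. By \eqref{Q}, for each pair of approximations the number of visits is the product of the two lengths times $e^{O(\vartheta^k)}$. So the left side of \eqref{disc} is at most
\[
C\vartheta^kH_L|E|+CH_L/H_{L-2k}\le CR^{1-\log(1/\vartheta)/(4\Lambda)}+CW_L\sqrt R .
\]
Take $\theta$ to be the larger of the two exponents.
\end{proof}

\subsection{Proofs of the two propositions}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Let $L$ be the first level with $H_L\ge N$. By Lemma~\ref{lem:W}, $\cD_N\le(H_L/H_{L-1})\cD_{H_L}\le CW_L^2$. If $W_L>t\ge1$, there are $l$ and $k\ge1$ with $H_l<N$ and
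\[
H_{l+k}/H_l\ge\max(N/H_l,\,te^{\Lambda k})\ge(Nte^{\Lambda k}/H_l)^{1/2}.
\]
By \eqref{moment} and Markov's inequality, the probability of this is at most
\[
t^{-\epsilon/2}\sum_{k\ge1}2^{-k}\ \mathbb E\sum_{l:\,H_l<N}(H_l/N)^{\epsilon/2}.
\]
The inner sum is bounded, by \eqref{balance}. The proposition follows with $\epsilon_0=\epsilon/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:towers}]
By \eqref{moment}, $\mathbb E\,W_L^\epsilon\le2$. By Fatou's lemma, for almost every $T$ there is an integer $w$ with $W_L\le w$ infinitely often.

Let $\mathcal V\subset\Delta$ be open and non-empty, and let $E_L$ be the event that $W_L\le w$ and $\lambda^{(n_L)}/|I^{(n_L)}|\in\mathcal V$. The variable $W_L$ is $\cB_{n_L}$-measurable. By (R2) and \eqref{balance}, $\mathbb P(E_L\mid\cB_{n_L})\ge c(\mathcal V)>0$ whenever $W_L\le w$. Apply L\'evy's zero-one law to $\bigcup_{L\ge L_0}E_L$ for each $L_0$. It shows that, almost surely, $E_L$ occurs infinitely often if $W_L\le w$ does. Let $\mathcal V$ run over a countable base. Then, for almost every $T$, every point of $\overline\Delta$ is a limit of normalized length vectors along levels $L\to\infty$ with $W_L\le w$.

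The permutation at the end of $\gamma_0$ reverses the order of some pair $i<j$. Given $K$, choose such levels along which the $i$-th and $j$-th normalized lengths tend to $1-1/K$ and $1/K$. Write $\ell=|I^{(n_L)}|$, and $h_i,h_j$ for the two heights. The induced map translates the two intervals by $\ell(1/K+o(1))$ and $\ell(1/K-1+o(1))$.

Let $(J,h)$ be the $i$-th tower. Its drift is $\delta=\ell(1/K+o(1))$, and its measure is at least $1-\nu/K-o(1)$. Also $\cD_h\le C\nu w$, by Lemma~\ref{lem:W}.

Let $J'=\ell\cdot(\varepsilon,1/K-\varepsilon)$, where $\varepsilon\to0$ slowly enough. Its first $K$ images under the induced map, starting with $J'$, are disjoint. The first $K-1$ lie in the $i$-th interval and the last in the $j$-th. So $J'$ is the base of a tower of height $h'=(K-1)h_i+h_j$ and drift $o(\ell)$. The identity $\langle\lambda^{(n_L)},h^{(n_L)}\rangle=1$ and \eqref{balance} give $\ell h'/K\to1$. Hence $h'|J'|\to1$ and $h'\delta\to1$. Finally $\cD_{h'}\le(K+\nu)\cD_h$, so the towers $(J',h')$ form a regular sequence.
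\end{proof}

\end{document}
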